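\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{con}{Consequence}
\newtheorem*{co}{The boundedness conjecture}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cO}{\mathcal O}
\begin{document}
\title{On the $\ell$-adic regulator of an arbitrary number field for variable $\ell$\\
(The linear subgroup theorem modulo a fixed power of $\ell$)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a version of the $\ell$-adic linear subgroup theorem in which exact relations at one prime are replaced by congruences modulo $\ell^N$, with $N$ fixed, at a positive proportion of primes. It follows that, for every number field, at least one third of the elementary divisors of the $\ell$-adic regulator matrix divide $\ell^N$ for all $\ell$ outside a set of upper density $O(N^{-\kappa})$, where $\kappa>0$. Outside such a set, a fixed finite set of Frobenius elements generates a subgroup of index at most $\ell^N$ in the Galois group of the maximal Abelian $\ell$-extension unramified outside $\ell$. The results are unconditional.
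\end{abstract}

\section{Introduction}
Fix a number field $K$ of degree $n$, with ring of integers $\cO_K$ and unit group $U(K)$ of rank $r\geqslant1$. For an odd prime $\ell$ unramified in $K$, the logarithm defines a map
\[
\log_\ell\colon U(K)\otimes\Z_\ell\longrightarrow\cO_K\otimes\Z_\ell .
\]
Write its elementary divisors as $\ell^{n_1(\ell)},\ldots,\ell^{n_r(\ell)}$, where $1\leqslant n_1(\ell)\leqslant\dots\leqslant n_r(\ell)\leqslant\infty$. The Leopoldt conjecture says that $n_r(\ell)$ is finite.

Kuz'min \cite{Ku} attached to the universal norms of the cyclotomic $\Z_\ell$-extension a further regulator $\mathfrak R_\ell(K)$, and deduced its non-vanishing from the algebraic independence of $\ell$-adic logarithms. A proof of this independence, and of the conjectures of Leopoldt and Gross--Kuz'min, has recently been announced \cite{OAI} (we follow the account in \cite{Sh}). We make no use of it. These statements concern one prime at a time. They assert that certain Galois groups are finite, and leave open how large the groups are as $\ell$ varies.

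Gras \cite{Gr} conjectures that $n_r(\ell)=1$ for all large $\ell$; see also \cite{BGKK}. The usual estimates are very far from this. Yu's bounds for linear forms in $\ell$-adic logarithms \cite{Yu} contain the norm of the prime as a factor. Stewart's bound \cite{St} for the valuation of a single logarithm is of size $\ell^{1-o(1)}$. The $abc$ conjecture gives infinitely many $\ell$ with $n_r(\ell)=1$ for certain fields of small degree \cite{MR}.

Call a function $\nu(\ell)\in[0,\infty]$, defined on a set of primes, \emph{almost bounded} if there are $C,\kappa>0$ such that for every $N\geqslant1$ the set $\{\ell:\nu(\ell)\geqslant N\}$ has upper density at most $CN^{-\kappa}$ among all primes. In that case $\nu(\ell)\leqslant\psi(\ell)$ outside a set of density zero, however slowly $\psi$ tends to infinity. We study the following weak form of the conjecture of Gras.

\begin{co}
For every number field $K$, all the functions $n_1(\ell),\ldots,n_r(\ell)$ are almost bounded.
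\end{co}

We do not prove it in full. We prove that, for \emph{every} $K$, the first $\lceil r/3\rceil$ of these functions are almost bounded. For fixed $\ell$, Waldschmidt \cite{W1} showed that the first $\lceil r/2\rceil$ exponents are finite. Our theorem is a counterpart of his that is uniform in $\ell$.

The paper is arranged as follows.

Section 2 recalls what is needed from class field theory, together with Philippon's zero estimate and Fel'dman's polynomials.

Section 3 contains the main result, Theorem 1. It bounds from below the rank modulo $\ell^N$ of a matrix of linear forms in logarithms. Its model is the linear subgroup theorem of Waldschmidt and Roy \cite{W1,Ro,W2}. The usual proof raises all numbers to the power $N\fl-1$, which multiplies their heights by about $\ell$ or more. We pay this cost once for all primes of size $X$, by constructing a single determinant that is divisible by a high power of each of them. We interpolate at the points $(t,\gamma^t\phi(\gamma)^h)$, where $\phi$ is a Frobenius automorphism, $t=O(X)$ and $h$ is bounded. The substitution $(t,h)\mapsto(t+\ell j,h-j)$ does not change such a point modulo $\fl$. Interpolation determinants are due to Laurent (see \cite{W2}). The idea of accumulating Frobenius congruences over many primes is familiar from Dobrowolski's work \cite{Do} on Lehmer's problem.

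Section 4 gives the applications. Theorem 2 treats the regulator one Artin character at a time, as was done for fixed $\ell$ in \cite{Br,EKW,La}. If a character of degree $d$ occurs $m$ times in the units, then at least $md/(d+2m)$ of its $m$ exponents are almost bounded. This gives the proportion $1/3$ in general. It gives the whole conjecture for certain fields, among them the totally imaginary sextic fields with group $S_6$. Theorem 3 shows, for every $K$, that a suitable fixed set of $2n(n-1)+1$ primes can split completely only in small Abelian $\ell$-extensions unramified outside $\ell$, for most $\ell$. Finally, Proposition 4.1 relates the exponents $n_i(\ell)$ to $\mathfrak R_\ell(K)$.

\section{Preliminary results}
Since only densities matter, we discard finitely many primes whenever it is convenient. In particular, $\ell$ is always odd and unramified in the fields under consideration.

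Let $M$ be a matrix over a discrete valuation ring with prime element $\ell$. We denote by $\nu_1(M)\leqslant\nu_2(M)\leqslant\cdots$ the exponents of its elementary divisors, with $\nu_i(M)=\infty$ for $i>\operatorname{rank}M$. By the Smith normal form, $\nu_{s+1}(M)\geqslant N$ means that the columns of $M$ are congruent modulo $\ell^N$ to vectors in one direct summand of rank $s$.

Let $\mathcal G_\ell(K)$ be the Galois group of the maximal Abelian $\ell$-extension of $K$ unramified outside $\ell$. The logarithm identifies the principal units of $\cO_K\otimes\Z_\ell$ with $\ell(\cO_K\otimes\Z_\ell)$, so class field theory gives the following.

\begin{prop}\label{cft}
If $\ell$ does not divide the class number of $K$, then
\[
\mathcal G_\ell(K)\cong\frac{\ell(\cO_K\otimes\Z_\ell)}{\log_\ell(U(K)\otimes\Z_\ell)}
\cong\Z_\ell^{\,n-r}\oplus\bigoplus_{i=1}^r\Z_\ell/\ell^{\,n_i(\ell)-1}\Z_\ell ,
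\]
where $\ell^\infty=0$.
\end{prop}

Next consider $\mathbf G=\mathbb G_a^k\times\mathbb G_m^d$ over $\mathbb C$, and put $g=k+d$. Its connected algebraic subgroups are the products $V\times T_Y$. Here $V\subseteq\mathbb C^k$ and $Y\subseteq\Q^d$ are subspaces, and $T_Y$ is the torus defined by $y^u=1$ for all $u\in Y\cap\Z^d$. We use the following case of Philippon's zero estimate (\cite{Ph}; \cite[Theorem 8.1]{W2}).

\begin{prop}\label{zero}
Let $\Sigma\subset\mathbf G(\mathbb C)$ be a finite set containing the identity, let $\mathcal W$ be a subspace of $\operatorname{Lie}\mathbf G$, and let $A,D,m$ be positive integers. Let $P(x,y)$ be a non-zero polynomial of degree at most $A$ in each $x_i$ and at most $D$ in each $y_i$. Suppose that all its derivatives of order $\leqslant gm$ along $\mathcal W$ vanish at every product of $g$ elements of $\Sigma$. Then there is a subgroup $\mathbf H=V\times T_Y\neq\mathbf G$ such that
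\[
m^{\dim\mathcal W/(\mathcal W\cap\operatorname{Lie}\mathbf H)}\cdot\#(\Sigma\bmod\mathbf H)\leqslant c_0\,A^{k-\dim V}D^{\dim Y},
\]
where $c_0$ depends only on $k$ and $d$.
\end{prop}

In the additive variables we use Fel'dman's polynomials. Fix an integer $J\geqslant1$. For $a=qJ+a'$ with $0\leqslant a'<J$, put
\[
\Delta_a(x)=\binom xJ^{q}\binom x{a'} .
\]
This polynomial has degree $a$, and its coefficients are $\ell$-integral for $\ell>J$. The next lemma is standard.

\begin{lemma}\label{feld}
Let $\Lambda=\operatorname{lcm}(1,\ldots,J)$, $t\in\Z$ and $\tau\geqslant0$. Then
\[
\Lambda^\tau\,\frac{\Delta_a^{(\tau)}(t)}{\tau!}\in\Z,\qquad
\Bigl|\frac{\Delta_a^{(\tau)}(t)}{\tau!}\Bigr|\leqslant\Bigl(\frac{3(|t|+1+J)}J\Bigr)^{a+J}.
\]
\end{lemma}
\begin{proof}
Let $j\leqslant J$ and let $p$ be a prime. By Gauss's lemma, the content of $\prod_{0\leqslant i<j}(t-i+\Lambda z)\in\Z[z]$ has $p$-adic valuation
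\[
\sum_i\min\bigl(v_p(t-i),v_p(\Lambda)\bigr)\geqslant\sum_{c\geqslant1,\ p^c\leqslant J}\lfloor j/p^c\rfloor=v_p(j!).
\]
Hence $\binom{t+\Lambda z}j\in\Z[z]$, and so $\Delta_a(t+\Lambda z)\in\Z[z]$. This is the first assertion. For complex $x$ we have $|\binom xj|\leqslant(|x|+J)^J/J!\leqslant(3(|x|+J)/J)^J$. The second assertion follows from Cauchy's inequality on the circle $|x-t|=1$.
\end{proof}

\begin{lemma}\label{dyad}
Let $\mathcal P$ be a set of primes of upper density $\delta>0$. There are arbitrarily large integers $X$ for which the sum of $\log\ell$ over $\ell\in\mathcal P\cap(X/2,X]$ is at least $\delta X/8$.
\end{lemma}
\begin{proof}
Otherwise, summing over $X=2^i$, we get $\sum_{\ell\in\mathcal P,\,\ell\leqslant x}\log\ell\leqslant\delta x/2+O(1)$. By the prime number theorem, $\mathcal P$ then has upper density at most $\delta/2$.
\end{proof}

\section{The linear subgroup theorem for variable $\ell$}
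Let $F$ be a finite Galois extension of $\Q$. For a prime $\fl\mid\ell$ of $F$, let $\cO_\fl$ be the ring of integers of the completion and $\phi_\fl$ the Frobenius automorphism. If $\alpha\in F^\times$ is a unit at $\fl$, put
\begin{equation}\label{lam}
\lambda_\fl(\alpha)=\log\frac{\alpha^\ell}{\phi_\fl(\alpha)}\in\ell\cO_\fl,
\qquad\text{so that}\qquad
\alpha^\ell=\phi_\fl(\alpha)\exp\lambda_\fl(\alpha).
\end{equation}
When $\ell$ splits completely in $F$, this is just $(\ell-1)\log\alpha$.

Fix points $\gamma_1,\ldots,\gamma_k\in(F^\times)^d$, where $k\geqslant1$, and a $b\times d$ matrix $B$ over $\cO_F$ of rank $b\geqslant1$. We apply $\lambda_\fl$ to points coordinate by coordinate. The object of study is the $b\times k$ matrix
\[
M_\fl=\bigl(B\lambda_\fl(\gamma_1),\ldots,B\lambda_\fl(\gamma_k)\bigr).
\]

Write $\gamma^t=\prod\gamma_j^{t_j}$. The rule $(t,u)\mapsto(\gamma^t)^u$ defines a bilinear map $\Q^k\times\Q^d\to F^\times\otimes\Q$. For a subspace $Y\subseteq\Q^d$, let $Y^\perp\subseteq\Q^k$ be its annihilator under this map. Let $\mathcal B\subseteq F^d$ be the row space of $B$. Put
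\[
d_Y=\dim Y,\qquad k_Y=k-\dim Y^\perp,\qquad b_Y=\dim_F(FY\cap\mathcal B).
\]

\begin{theorem}
Put $\mu=(d+2k)/b$, and suppose that
\begin{equation}\label{bal}
\mu\,b_Y\leqslant d_Y+2k_Y\quad\text{for every subspace }Y\subseteq\Q^d.
\end{equation}
Let $s$ be an integer with $0\leqslant s<kb/(d+2k)$. Then $\max_{\fl\mid\ell}\nu_{s+1}(M_\fl)$ is almost bounded. More precisely, for $N\geqslant2$, the primes $\ell$ at which it is at least $N$ have upper density $O(N^{-\kappa}\log N)$, where
\[
\kappa=\frac{kb-s(d+2k)}{(d+2k-b)(d+k)} .
\]
\end{theorem}

\begin{proof}
Note that $\mu>1$ and $s<b$. Put
\[
g=d+k,\qquad e=d-b,\qquad\eta=k-\mu s>0,
\]
and fix a basis $w_1,\ldots,w_e\in\cO_F^d$ of $W=\ker B$. The constants $c_1,c_2,\ldots$ depend only on these fixed data.

Let $E>\max(c_0,2)$ be an integer. With the constant $c_1\geqslant1$ to be fixed in Lemma \ref{local}, define
\[
S=\bigl\lceil(c_1E^{k+e+s})^{1/\eta}\bigr\rceil,\qquad D=\lfloor S^{\mu-1}\rfloor,\qquad m=EDS .
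\]
Since $\eta+\mu(k+e+s)=(\mu-1)g=\eta/\kappa$, we have $m\leqslant c_2E^{1/\kappa}$. Let $\delta$ be the upper density of the primes $\ell$ that have a divisor $\fl$ with $\nu_{s+1}(M_\fl)\geqslant m$. We shall prove that
\begin{equation}\label{goal}
\delta\leqslant c_3\,\frac{\log E}E .
\end{equation}
The theorem follows on taking $E=\lfloor(N/c_2)^\kappa\rfloor$ for large $N$.

Assume that $\delta>0$. By Lemma \ref{dyad} there are an arbitrarily large integer $X$, an element $\phi\in G(F/\Q)$ and a set $\mathcal P$ of primes in $(X/2,X]$ such that
\begin{equation}\label{mass}
\sum_{\ell\in\mathcal P}\log\ell\geqslant\frac{\delta X}{8[F:\Q]},
\end{equation}
and such that each $\ell\in\mathcal P$ has a divisor $\fl$ with $\phi_\fl=\phi$ and $\nu_{s+1}(M_\fl)\geqslant m$. The numbers $E,S,D,m$ do not depend on $X$, and we take $X$ large with respect to them. Put
\[
A=DSX,\qquad J=\lfloor X/E\rfloor,\qquad L=A^kD^d .
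\]

We form a matrix $\mathcal M$ over $F$. Its columns correspond to the $L$ linearly independent polynomials
\[
P_{a,u}(x,y)=\Delta_{a_1}(x_1)\cdots\Delta_{a_k}(x_k)\,y^u,\qquad0\leqslant a_i<A,\quad0\leqslant u_i<D .
\]
Its rows correspond to quadruples of vectors $t,h,\tau\in\Z_{\geqslant0}^k$ and $\sigma\in\Z_{\geqslant0}^e$ with
\[
t_i\leqslant gSX,\qquad h_i\leqslant gS,\qquad|\tau|+|\sigma|\leqslant gm .
\]
The entry is the coefficient of $\xi^\tau\zeta^\sigma$ in $P_{a,u}\bigl(t+\xi,\ \gamma^t\phi(\gamma)^h\exp(\sum\zeta_iw_i)\bigr)$, namely
\begin{equation}\label{entry}
\prod_{i=1}^k\frac{\Delta_{a_i}^{(\tau_i)}(t_i)}{\tau_i!}\cdot\bigl(\gamma^t\phi(\gamma)^h\bigr)^u\cdot\prod_{i=1}^e\frac{(u\cdot w_i)^{\sigma_i}}{\sigma_i!}.
\end{equation}

\begin{lemma}\label{rank}
The matrix $\mathcal M$ has rank $L$.
\end{lemma}
\begin{proof}
Suppose not. Embed $F$ in $\mathbb C$. Then Proposition \ref{zero} applies with $\mathcal W=\mathbb C^k\times\mathbb CW$ and
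\[
\Sigma=\{(t,\gamma^t\phi(\gamma)^h):\ t,h\in\Z^k,\ 0\leqslant t_i\leqslant SX,\ 0\leqslant h_i\leqslant S\}.
\]
Let $\mathbf H=V\times T_Y$ be the resulting subgroup, and put $v=k-\dim V$. The image of $W$ in $\operatorname{Hom}(Y,F)$ has dimension $e_Y=d_Y-b_Y$. Therefore
\begin{equation}\label{ph}
m^{v+e_Y}\,\#(\Sigma\bmod\mathbf H)\leqslant c_0(DSX)^vD^{d_Y}.
\end{equation}

The map $t\mapsto\gamma^t\bmod T_Y$ has rank $k_Y$, so $\#(\Sigma\bmod\mathbf H)\geqslant X^{k_Y}$. As $X$ is large, \eqref{ph} forces $k_Y\leqslant v$.

The map $h\mapsto\phi(\gamma)^h\bmod T_Y$ also has rank $k_Y$. Choose $v$ coordinates of $t$ that are independent modulo $V$, and $k_Y$ coordinates of $h$ that are independent for this map. Varying only these, we obtain $\#(\Sigma\bmod\mathbf H)\geqslant(SX)^vS^{k_Y}$. Substitute this and $m=EDS$ in \eqref{ph}. Using \eqref{bal}, we get
\[
E^{v+e_Y}S^{v+e_Y+k_Y}\leqslant c_0D^{b_Y}\leqslant c_0S^{(\mu-1)b_Y}\leqslant c_0S^{e_Y+2k_Y}.
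\]
Since $v\geqslant k_Y$ and $E>c_0$, it follows that $v=e_Y=0$. Then $k_Y=0$ and $b_Y=d_Y$, so \eqref{bal} reads $\mu d_Y\leqslant d_Y$. Thus $Y=0$ and $\mathbf H=\mathbf G$, a contradiction.
\end{proof}

Fix a non-zero $L\times L$ minor $\Theta$ of $\mathcal M$.

\begin{lemma}\label{local}
If $c_1$ is large enough, then $\Theta\in\ell^{\lceil mL/2\rceil}\cO_\fl$ for each $\ell\in\mathcal P$ and its chosen divisor $\fl$.
\end{lemma}
\begin{proof}
Write $\cO=\cO_\fl$. We have $\ell>J$, and we may assume that $\ell>2(g+1)m$ and that $B\colon\cO^d\to\cO^b$ is onto. In particular, all factors in \eqref{entry} lie in $\cO$.

Modulo $\ell^m$, the columns of $M_\fl$ lie in a direct summand of $\cO^b$ of rank $s$. Its inverse image $Z$ under $B$ is a direct summand of $\cO^d$ of rank $e+s$, and it contains $w_1,\ldots,w_e$. Since $\lambda_\fl$ takes values in $\ell\cO$, for every $j\in\Z^k$ there is $z_j\in\ell Z$ with $\lambda_\fl(\gamma^j)\equiv z_j\pmod{\ell^m}$.

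Given a row, write $t=t^0+\ell j$ with $0\leqslant t_i^0<\ell$. Then $0\leqslant j_i\leqslant2gS$. Call the pair $(t^0,h+j)$ the \emph{class} of the row. There are at most $X^k(3gS+1)^k$ classes. By \eqref{lam},
\[
\gamma^t\phi(\gamma)^h\equiv y_0\exp z_j\pmod{\ell^m},\qquad y_0=\gamma^{t^0}\phi(\gamma)^{h+j},
\]
and $y_0$ depends only on the class. Choose coordinates on $Z$ from an $\cO$-basis, and consider the power series in $k+e+s$ variables
\[
Q_{a,u}(\xi,z)=P_{a,u}(t^0+\xi,\ y_0\exp z),\qquad z\in Z .
\]
Its coefficients in degree $i$ lie in $(i!)^{-1}\cO$. Modulo $\ell^m$, the entry \eqref{entry} is the coefficient of $\xi^\tau\zeta^\sigma$ in
\[
Q_{a,u}\Bigl(\ell j+\xi,\ z_j+\sum\zeta_iw_i\Bigr).
\]
A monomial of degree $i$ in $Q_{a,u}$ contributes its coefficient multiplied by an element of $\ell^{\max(0,\,i-gm)}\cO$, and this element does not depend on $(a,u)$.

For $i\geqslant(g+1)m$ the contribution is divisible by $\ell^m$. This is clear if $i<\ell$. If $i\geqslant\ell$, it follows from $i-gm-v_\ell(i!)\geqslant i/2-gm\geqslant m$. Hence, modulo $\ell^m$, every row of a given class is an $\cO$-linear combination of the same integral vectors. These are the vectors, indexed by $(a,u)$, of coefficients of $Q_{a,u}$ at the monomials of degree less than $(g+1)m$.

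Thus $\mathcal M=\mathcal M_0+\ell^m\mathcal M_1$, where both matrices are integral and $\mathcal M_0$ has rank at most
\[
R=X^k(3gS+1)^k\bigl((g+1)m\bigr)^{k+e+s}.
\]
The factor $X^k$ cancels in $R/L$. Using $D\geqslant S^{\mu-1}/2$, we find
\[
R/L\leqslant c_4(ES)^{k+e+s}D^{s-b}\leqslant c_5E^{k+e+s}S^{-\eta},
\]
where $c_4,c_5$ do not depend on $c_1$. For $c_1\geqslant2c_5$ this gives $R\leqslant L/2$. Expand $\Theta$ by linearity in its rows. Each non-zero term takes at least $L-R$ rows from $\ell^m\mathcal M_1$, which gives the required divisibility.
\end{proof}

It remains to bound the height of $\Theta$. Let $q$ be a common denominator of the coordinates of the $\gamma_j$. By Lemma \ref{feld}, every entry \eqref{entry} becomes an algebraic integer after multiplication by
\[
\mathfrak d=q^{2gkdA}\,\Lambda^{gm}\,(gm)! .
\]
Chebyshev's estimate $\log\Lambda=O(J)$ and the inequality $Jm\leqslant A$ give $\log\mathfrak d\leqslant c_6A$ for large $X$.

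Consider any complex embedding of $F$. By Lemma \ref{feld}, the first factor of \eqref{entry} has absolute value at most $(c_7ES)^{2kA}$. The second is at most $\exp(c_8A)$, and the third is bounded independently of $X$. Also $\log L\leqslant A$ for large $X$. So $\mathfrak d^L\Theta$ is a non-zero element of $\cO_F$, and all its conjugates have absolute value at most $\exp(c_9LA\log(ES))$.

Taking the norm and applying Lemma \ref{local} at all primes of $\mathcal P$ at once, we obtain
\[
\frac{mL}2\sum_{\ell\in\mathcal P}\log\ell\leqslant[F:\Q]\,c_9LA\log(ES).
\]
Now $mX=EA$, so \eqref{mass} gives $\delta E\leqslant c_{10}\log(ES)\leqslant c_3\log E$. This is \eqref{goal}.
\end{proof}

\begin{con}
Let $(\alpha_{ij})$ be a $d\times k$ matrix of multiplicatively independent elements of $F^\times$. If $0\leqslant s<kd/(d+2k)$, then $\max_{\fl\mid\ell}\nu_{s+1}\bigl((\lambda_\fl(\alpha_{ij}))\bigr)$ is almost bounded.
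\end{con}
To see this, take for $B$ the identity matrix. For $Y\neq0$ we have $k_Y=k$ and $b_Y=d_Y\leqslant d$, so \eqref{bal} holds. The case $d=5$, $k=2$, $s=1$ is an analogue, modulo $\ell^N$, of the six exponentials theorem.

\section{Applications to $\ell$-adic regulators}
Let $K'$ be the Galois closure of $K$, and put $G=G(K'/\Q)$ and $H=G(K'/K)$. Choose a Galois number field $F\supseteq K'$ over which all representations of $G$ are defined. For an irreducible character $\chi$ of $G$ we use the following notation:
\begin{itemize}
\item $e_\chi$ is its central idempotent and $d_\chi$ is its degree;
\item $m_\chi$ is its multiplicity in $U(K')\otimes F$;
\item $h_\chi$ is the dimension of the $H$-invariants of its representation.
\end{itemize}
Then $r=\sum h_\chi m_\chi$. By Dirichlet's unit theorem, $m_1=0$, and for $\chi\neq1$ the number $m_\chi$ is the dimension of the invariants of a complex conjugation. In particular $m_\chi\leqslant d_\chi$.

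For each $\ell\nmid|G|$ fix a divisor $\fl$ in $F$, and write $\cO=\cO_\fl$. As $\ell$ is unramified, extension of scalars turns the map $\log_\ell$ of the field $K'$ into the $G$-homomorphism
\[
\mathcal L\colon U(K')\otimes\cO\to\operatorname{Hom}_\cO(\cO[G],\cO),\qquad\mathcal L(\varepsilon)(u)=\log(u\varepsilon).
\]
The ring $\cO[G]$ is the product of the matrix rings $M_{d_\chi}(\cO)$. So the $\chi$-component of $\mathcal L$ is the direct sum of $d_\chi$ copies of one map $\cO^{m_\chi}\to\cO^{d_\chi}$. Let
\[
n_{\chi,1}(\ell)\leqslant\dots\leqslant n_{\chi,m_\chi}(\ell)
\]
be the exponents of the elementary divisors of this map. On taking $H$-invariants, we see that the list $n_1(\ell),\ldots,n_r(\ell)$ consists of the $n_{\chi,i}(\ell)$, each repeated $h_\chi$ times.

\begin{theorem}
Let $K$ be any number field. The function $n_{\chi,i}(\ell)$ is almost bounded for $1\leqslant i\leqslant\lceil m_\chi d_\chi/(d_\chi+2m_\chi)\rceil$. Consequently $n_1(\ell),\ldots,n_\rho(\ell)$ are almost bounded, where
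\[
\rho=\sum_\chi h_\chi\Bigl\lceil\frac{m_\chi d_\chi}{d_\chi+2m_\chi}\Bigr\rceil\geqslant\frac r3 .
\]
\end{theorem}
\begin{proof}
A maximum of finitely many almost bounded functions is almost bounded, so only the first assertion needs proof. Fix $\chi$ with $m_\chi\geqslant1$.

Let $\mathfrak A$ be the simple component of $\Q[G]$ belonging to $\chi$, and put $\mathcal U=\mathfrak A\cdot(U(K')\otimes\Q)$. With $o=[\Q(\chi):\Q]$, the dimensions of $\mathfrak A$ and $\mathcal U$ over $\Q$ are
\[
d=o\,d_\chi^2,\qquad k=o\,m_\chi d_\chi .
\]
Choose a basis $u_1,\ldots,u_d\in\Z[G]$ of $\mathfrak A$, and units $\varepsilon_1,\ldots,\varepsilon_k$ forming a basis of $\mathcal U$. These identify $\Q^d$ with $\mathfrak A$ and $\Q^k$ with $\mathcal U$. Let $\gamma_j$ be the point with coordinates $u_1\varepsilon_j,\ldots,u_d\varepsilon_j$. Let $B$ be an integral matrix whose rows form a basis of $\mathcal B=e_\chi F[G]\subseteq\mathfrak A\otimes F$. Then
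\[
b=d_\chi^2,\qquad\mu=o\,(d_\chi+2m_\chi)/d_\chi .
\]

We check \eqref{bal}. Put $\Phi(Y)=d_Y+2k_Y-\mu b_Y$. From the definitions,
\[
k_{Y+Y'}+k_{Y\cap Y'}\leqslant k_Y+k_{Y'},\qquad b_{Y+Y'}+b_{Y\cap Y'}\geqslant b_Y+b_{Y'} .
\]
Hence $\Phi(Y+Y')+\Phi(Y\cap Y')\leqslant\Phi(Y)+\Phi(Y')$. It follows that a sum of two subspaces minimizing $\Phi$ again minimizes it, so there is a largest minimizing subspace $Y_0$.

Here $Y^\perp$ is the annihilator of $Y$ in $\mathcal U$. For $\sigma,\tau\in G$ we have $(\sigma Y\tau)^\perp=\tau^{-1}Y^\perp$ and $\sigma\mathcal B\tau=\mathcal B$. Thus $\Phi(\sigma Y\tau)=\Phi(Y)$, and $Y_0$ is a two-sided ideal of the simple algebra $\mathfrak A$. Since $\Phi(0)=\Phi(\mathfrak A)=0$, the minimum of $\Phi$ is zero. This is \eqref{bal}.

Next we identify $M_\fl$. For all but finitely many $\ell$, the rows of $B$ form a basis of $e_\chi\cO[G]$, and the $e_\chi\varepsilon_j$ generate $e_\chi(U(K')\otimes\cO)$. The entries of $M_\fl$ are the numbers
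\[
\lambda_\fl(u\varepsilon_j)=\mathcal L(e_\chi\varepsilon_j)\bigl((\ell-\phi_\fl)u\bigr),
\]
where $u$ runs through the rows of $B$. The element $\ell-\phi_\fl$ is invertible in $\cO[G]$. So $M_\fl$ is obtained from the $\chi$-component of $\mathcal L$ by composing with a surjection onto its source and an isomorphism of its target. Therefore $n_{\chi,i}(\ell)=\nu_{s+1}(M_\fl)$ for $s=(i-1)d_\chi$.

Finally, the condition $s<kb/(d+2k)$ of Theorem 1 is exactly $i-1<m_\chi d_\chi/(d_\chi+2m_\chi)$.
\end{proof}

By Proposition \ref{cft}, Theorem 2 says that $\ell^N\mathcal G_\ell(K)$ can be generated by $n-\rho$ elements for all $\ell$ outside a set of upper density $O(N^{-\kappa})$, for some $\kappa>0$.

\medskip
{\bf Examples.} 1. Let $K$ be totally imaginary, and suppose that $G$ acts doubly transitively on its embeddings. Only one non-trivial character has $h_\chi\neq0$, and for it $h_\chi=1$, $d_\chi=2r+1$, $m_\chi=r$. Hence $\rho\geqslant r(2r+1)/(4r+1)>r/2$. For $n=6$ we get $\rho=r=2$, so the boundedness conjecture holds for all these sextic fields.

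2. In general, $\rho=r$ whenever $d_\chi>2m_\chi(m_\chi-1)$ for every $\chi$ with $h_\chi\neq0$. The simplest case is that in which all $m_\chi\leqslant1$. It needs only the case $s=0$ of Theorem 1, and it contains the fields of Brumer's theorem \cite{Br}, the Abelian extensions of $\Q$ and of imaginary quadratic fields.

\medskip
If we allow finitely many auxiliary primes, the rank obtained is maximal for every field.

\begin{theorem}
Let $K$ be any number field of degree $n$, and let $w>2n(n-1)$. Let $\mathfrak q_1,\ldots,\mathfrak q_w$ be primes of $K$ lying over distinct rational primes that split completely in $K$. Write $\ell^{\iota(\ell)}$ for the index in $\mathcal G_\ell(K)$ of the closed subgroup generated by their Frobenius elements. Then $\iota(\ell)$ is almost bounded.
\end{theorem}
\begin{proof}
Let $\alpha_j$ generate a positive power of $\mathfrak q_j$, and let $\sigma_1,\ldots,\sigma_n$ be the embeddings of $K$ into $F$. By the splitting hypothesis, the divisors of the $nw$ numbers $\sigma_i\alpha_j$ have non-empty, pairwise disjoint supports. These numbers are therefore multiplicatively independent.

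Apply the consequence of Theorem 1 with $d=w$, $k=n$ and $s=n-1$. The inequality $n-1<nw/(w+2n)$ is our assumption on $w$. Transposition preserves elementary divisors, so $\nu_n$ of the $n\times w$ matrix $(\lambda_\fl(\sigma_i\alpha_j))$ is almost bounded.

This matrix equals $(\ell-\Pi)(\log\sigma_i\alpha_j)$, where $\Pi$ is the permutation matrix of $\phi_\fl$ on the embeddings. As $\ell-\Pi$ is invertible over $\cO$, the group
\[
\ell(\cO_K\otimes\Z_\ell)\Big/\sum_j\Z_\ell\log_\ell\alpha_j
\]
has order at most $\ell^{n(\nu_n-1)}$. By Proposition \ref{cft} and the reciprocity law for the $\alpha_j$, it maps onto the quotient of $\mathcal G_\ell(K)$ by the Frobenius elements.
\end{proof}

We end by returning to Kuz'min's regulator. Suppose that $\ell$ splits completely in $K$. Let $K_\infty/K$ be the cyclotomic $\Z_\ell$-extension, with Galois group $\Gamma$. Let $U_{S,1}(K)$ be the group of universal norms among the completed $\ell$-units, and let $D(K)$ be the free $\Z_\ell$-module on the primes over $\ell$. Then $\mathfrak R_\ell(K)$ is the Gram determinant of the divisors of a basis of $U_{S,1}(K)$, for the standard scalar product on $D(K)$.

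Let $T$ be the Galois group of the maximal Abelian unramified $\ell$-extension of $K_\infty$ in which the primes over $\ell$ split completely. Let $f_T$ be its characteristic power series.

\begin{prop}
Let $K$ be totally real and Galois over $\Q$. Let $\ell$ split completely in $K$ and be prime to the class number, and suppose that $n_r(\ell)<\infty$. Then
\[
\tfrac12\,v_\ell(\mathfrak R_\ell(K))+v_\ell(f_T(0))=\sum_{i=1}^r\bigl(n_i(\ell)-1\bigr).
\]
\end{prop}
\begin{proof}
The proof of \cite[Theorem 1]{Ku} gives exact sequences
\[
0\to U_{S,1}(K)\to D(K)\to W_0\to0,\qquad 0\to T^\Gamma\to W_0\to X_0\to T_\Gamma\to0,
\]
where $X_0$ is the kernel of $\mathcal G_\ell(K)\to\Gamma$. Here we have identified the local universal norms $\prod_{v\mid\ell}\ell^{\Z_\ell}$ with $D(K)$. By Proposition \ref{cft}, the right side of our formula is $v_\ell(|X_0|)$. By the first sequence, $\mathfrak R_\ell(K)$ is $|W_0|^2$ times a unit. By the second, $|X_0|/|W_0|=|T_\Gamma|/|T^\Gamma|$, and this Euler characteristic has the same valuation as $f_T(0)$.
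\end{proof}

Both terms on the left are non-negative. So, for such a field, the boundedness conjecture implies that $v_\ell(\mathfrak R_\ell(K))$ is almost bounded on the split primes. Theorem 2 gives this whenever $\rho=r$.

\medskip
{\bf Remark.} For fixed $\ell$, the theorem of Waldschmidt and Roy has $d+k$ where Theorem 1 has $d+2k$. The extra $k$ comes from the possible values of $h+j$ in Lemma \ref{local}, whose number is of order $S^k$. It is the reason for the proportion $1/3$ in place of $1/2$, and we do not know how to remove it.

\begin{thebibliography}{99}
\bibitem{BGKK} G. B\"ockle, D.-A. Guiraud, S. Kalyanswamy, C. Khare, \emph{Wieferich primes and a mod $p$ Leopoldt conjecture}, preprint, 2018.
\bibitem{Br} A. Brumer, \emph{On the units of algebraic number fields}, Mathematika 14 (1967), 121--124.
\bibitem{Do} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979), 391--401.
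\bibitem{EKW} M. Emsalem, H. Kisilevsky, D. Wales, \emph{Ind\'ependance lin\'eaire sur $\overline{\Q}$ de logarithmes $p$-adiques de nombres alg\'ebriques et rang $p$-adique du groupe des unit\'es d'un corps de nombres}, J. Number Theory 19 (1984), 384--391.
\bibitem{Gr} G. Gras, \emph{Les $\theta$-r\'egulateurs locaux d'un nombre alg\'ebrique: conjectures $p$-adiques}, Canad. J. Math. 68 (2016), 571--624.
\bibitem{Ku} L. V. Kuz'min, \emph{On a new type of the $\ell$-adic regulator for algebraic number fields}, arXiv:1402.1504.
\bibitem{La} M. Laurent, \emph{Rang $p$-adique d'unit\'es et action de groupes}, J. reine angew. Math. 399 (1989), 81--108.
\bibitem{MR} C. Maire, M. Rougnant, \emph{A note on $p$-rational fields and the $abc$-conjecture}, Proc. Amer. Math. Soc. 148 (2020), 3263--3271.
\bibitem{OAI} OpenAI, \emph{The conjectures of Leopoldt and Gross--Kuz'min}, preprint, December 2026.
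\bibitem{Ph} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986), 355--383; errata and addenda, 115 (1987), 397--398.
\bibitem{Ro} D. Roy, \emph{Matrices whose coefficients are linear forms in logarithms}, J. Number Theory 41 (1992), 22--47.
\bibitem{Sh} R. Shimizu, \emph{The pro-$p$ anabelian geometry of number fields with a complex prime}, arXiv:2612.29355.
\bibitem{St} C. L. Stewart, \emph{On divisors of Lucas and Lehmer numbers}, Acta Math. 211 (2013), 291--314.
\bibitem{W1} M. Waldschmidt, \emph{Transcendance et exponentielles en plusieurs variables}, Invent. Math. 63 (1981), 97--127.
\bibitem{W2} M. Waldschmidt, \emph{Diophantine approximation on linear algebraic groups}, Grundlehren Math. Wiss. 326, Springer, 2000.
\bibitem{Yu} K. Yu, \emph{$p$-adic logarithmic forms and group varieties III}, Forum Math. 19 (2007), 187--280.
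\end{thebibliography}
\end{document}
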